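\documentclass{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Slice}{\mathrm{Slice}}

\begin{document}
\title{Constant Probe Samplers for Symmetric Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
A cell-probe sampler turns independent uniform symbols from $[n]$ into an
$n$-bit string, reading only a few symbols for each output bit. Alekseev,
G\"o\"os, Myasnikov, Riazanov and Sokolov (STOC 2026) conjectured that sampling
a uniform string with exactly $n/2$ ones needs $\omega(1)$ adaptive probes. They
noted that this is open even for nonadaptive probes.

We disprove the conjecture. Every symmetric distribution on $\{0,1\}^n$ can be
sampled, within any inverse polynomial error, with $O(1)$ adaptive probes. The
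best earlier bound that we know of for weight $n/2$ is $O(\log n)$. Our sampler
is built on the interval trees that Krebs, Limaye, Mahajan and Sreenivasaiah used
to obtain small depth proof systems.

We also show that the nonadaptive version of the conjecture is true:
$\Omega(\log n/\log\log n)$ probes are needed. This is tight up to the factor
$\log\log n$.
\end{abstract}

\section{Introduction}

Consider a function $f$ that maps an array of cells, each holding a symbol from
$[n]$, to a string of $n$ bits. When the cells are filled at random, $f$ samples
a distribution. The cost of $f$ is the number of cells that must be probed to
find one output bit. The study of such samplers was initiated by Viola
\cite{Vio12}. A basic test case is $\Slice^n_k$, the uniform distribution on
strings with exactly $k$ ones. Its bits are almost independent, and yet they obey
an exact global constraint. How many probes does it take to enforce this
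constraint?

If a cell holds a single bit, a constant number is not enough
\cite{FLRS23,KOW24}. In fact, Kane, Ostuni and Wu \cite{KOW26} show that with
$O(1)$ bit probes, the only symmetric distributions within reach are essentially
mixtures of product distributions and of the two parity classes. On the other
hand, $O(\log n)$ adaptive probes suffice for every slice, by results of Viola
\cite{Vio12} and Czumaj \cite{Czu15}; see \cite{FLRS23}.

Much less is known when a cell holds a symbol from $[n]$, since two adaptive
probes can then reach any of $n$ cells. There are lower bounds for prefix sums
\cite{Vio23}, and adaptivity can make a nearly linear difference \cite{BKMO26}.
Alekseev et al.\ \cite{AGMRS26} proved that permutations need
$(\log n)^{\Omega(1)}$ adaptive probes. They conjectured
\cite[Section~7]{AGMRS26} that $\Slice^n_{n/2}$ needs $\omega(1)$ adaptive
probes, and pointed out that the nonadaptive case is open as well. One might hope
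to get a sampler from a succinct dictionary. Indeed, a set can be stored with
$\mathrm{poly}\log n$ redundant bits and queried with $O(1)$ probes
\cite{Yu20,HLYZZ24}. But running such a dictionary on random memory only
guarantees error $1-2^{-\mathrm{poly}\log n}$ \cite{Vio12}.

A related task is to match only the support of the distribution; this is the task
of a proof system. For slices, Krebs, Limaye, Mahajan and Sreenivasaiah
\cite{KLMS13} label each node of an interval tree with a claimed number of ones.
The root label is hardwired, and where labels disagree the output is repaired
using a fixed witness. An output bit inspects all the labels above it, so it
reads $\Theta(\log n)$ of them. We start from this construction.

\subsection*{Our Results}

Our main result (Theorem~\ref{thm:main}) is that $O(1)$ adaptive probes suffice
to sample $\Slice^n_k$, for every $k$ and with any inverse polynomial error. This
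disproves the conjecture of \cite{AGMRS26}. Like a proof system, our sampler is
sound on every input: its output always has exactly $k$ ones. The bound extends
to all symmetric distributions (Corollary~\ref{cor:sym}). The construction is
non-uniform, and the constant is very large.

The idea is to hardwire \emph{every} label of the interval tree, and to repair a
disagreement at \emph{every} node. Repairs at different levels are then
independent. Each output bit is assigned at random to at most one level, and it
can ignore all the others. The difficulty is to make the repaired string uniform.
For this we use signed compound Poisson measures, which go back to Kornya
\cite{Kor83} and Presman \cite{Pre83}, and an expansion in the spirit of the
canonical cluster expansion \cite{PT12}. Splitting the output into buckets of
polylogarithmic weight is familiar from succinct dictionaries
\cite{Yu20,HLYZZ24}. We prove all the statements about these objects that we
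need.

We then show that adaptivity is essential. Nonadaptive samplers for
$\Slice^n_{n/2}$ need $\Omega(\log n/\log\log n)$ probes, even for error close to
$1$ (Theorem~\ref{thm:lower}). This settles the other question of
\cite{AGMRS26} mentioned above.

\section{Preliminaries}

\begin{definition}
A \emph{sampler with $d$ probes} is a map $f:[n]^N\to\{0,1\}^n$, for any $N$, in
which each output bit is computed by a decision tree of depth at most $d$ that
queries cells. It is \emph{nonadaptive} if each output bit reads a fixed set of
at most $d$ cells. Its \emph{error} for a distribution is the total variation
distance between that distribution and the output of $f$ on a uniform input.
\end{definition}

Throughout, $n$ is sufficiently large, $\ell=\lceil\ln n\rceil$, and
$\delta=n^{-C}$ for a large constant $C$. A quantity is \emph{negligible} if it
is $n^{-\omega(1)}$, uniformly in the other parameters. It is \emph{small} if it
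is at most $n^{O(1)}\delta$, with an exponent that does not depend on $C$. The
number of probes may depend on $C$.

A \emph{word} is a block of $O(1)$ cells. By rounding probabilities, any
distribution with $n^{O(C)}$ outcomes can be drawn from one word with error
$\delta$, using only outcomes in its support. The distribution may depend on
words drawn earlier. We use at most $n^{O(1)}$ words, with an absolute constant
in the exponent, so the total rounding error is small. We do not mention it
again.

We identify a signed measure on vectors of nonnegative integers with its
generating series. Thus products are convolutions, and the total mass is the
value at $(1,\dots,1)$. The norm $\|\cdot\|$ of a series is the sum of the
absolute values of its coefficients. It is submultiplicative.

The next two facts are used only in Section~\ref{sec:lower}. A \emph{dependency
graph} for a family of random variables is a graph in which any two disjoint
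vertex sets with no edge between them are independent.

\begin{proposition}[Hanson--Wright; see \cite{RV13}]\label{prop:HW}
If $y$ is uniform in $\{\pm1\}^n$ and $M$ is a real matrix with zero diagonal,
then
\[
\Pr[|y^TMy|\ge t]\le
2\exp\bigl(-\Omega(\min\{t^2/\|M\|_F^2,\ t/\|M\|_{\mathrm{op}}\})\bigr).
\]
\end{proposition}

\begin{proposition}[\cite{BR89}]\label{prop:BR}
Let $y_1,\dots,y_n\in\{\pm1\}$ have a dependency graph of degree at most
$\Delta\ge1$, and let their sum have variance $\sigma^2>0$. The distribution
function of the standardized sum is everywhere within
$O((n\Delta^2/\sigma^3)^{1/2})$ of the standard normal one.
\end{proposition}

\section{Placing Objects with Few Probes}

We need two ways of placing objects at random so that a location can find out
what it has received. The first places a few objects without collisions.

\begin{lemma}\label{lem:inj}
Let $b\ge1$ be a constant, $s\le\ell^b$ and $s\le w\le n$. A uniform injection
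$\pi:[s]\to[w]$ can be drawn with small error so that, for each $x\in[w]$,
$O(1)$ probes find the preimage of $x$ or show that there is none. Every input
yields an injection.
\end{lemma}

\begin{proof}
First let $w\le\ell^{O(1)}$. It suffices to draw a uniform permutation of $[w]$
that can be evaluated with $O(1)$ probes, and to let $\pi$ be a restriction of
its inverse. Put $R=\lfloor\ell^{1/3}\rfloor$. If $w\le R$, one word suffices.
Otherwise split $[w]$ into $R$ nearly equal intervals $A_1,\dots,A_R$. The
\emph{table} of a permutation $\rho$ is the matrix $(|\rho(A_i)\cap A_j|)_{i,j}$.
There are at most $(w+1)^{R^2}\le n$ tables. Fix a witness permutation for each
table. Draw the table of a uniform permutation from one word, and let $\rho_0$ be
its witness. The permutations with this table form the double coset $H\rho_0H$,
where $H$ is the group of permutations preserving each interval. So we output
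$\rho_1\rho_0\rho_2$, where $\rho_1,\rho_2$ are independent and uniform in $H$,
and are drawn recursively on each interval. An evaluation reads one word and
makes two recursive calls. The recursion has constant depth.

Now let $L=3\ell^{2b}$ and $w>L^2$. Split $[w]$ into parts with sizes between $L$
and $2L$, and let $w_x$ be the size of part $x$. We first choose the part $x_r$
of each $r\in[s]$. We then permute each part as above, and send $r$ to the image
of the $r$th element of part $x_r$.

Let $\lambda$ be the distribution in which the $x_r$ are independent and
$\Pr[x_r=x]=w_x/w$. The required distribution has density, with respect to
$\lambda$, proportional to
\[
\Phi=\prod_{r}\Bigl(1-\sum_{r'<r}\frac{[x_{r'}=x_r]}{w_{x_r}}\Bigr)
=\sum_F g_F,\qquad
g_F=\prod_{(r',r)\in F}\frac{-[x_{r'}=x_r]}{w_{x_r}}.
\]
Here $F$ ranges over sets of pairs $r'<r$ with distinct second entries. At most
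$s^{2j}$ such sets have size $j$. We have $|g_F|\le L^{-|F|}$, and averaging over
the second entries in decreasing order gives $\E_\lambda|g_F|=w^{-|F|}$. Since
$s^2\le\sqrt w/3$, we have $\E_\lambda\Phi\ge1/2$, and the terms with
$|F|>q=\lceil2C\ln n/\ln w\rceil$ have total $L^1(\lambda)$ norm at most
$\delta$. The other terms add up to
\[
\Bigl(1-\sum_{1\le|F|\le q}L^{-|F|}\Bigr)
+\sum_{1\le|F|\le q}\bigl(L^{-|F|}+g_F\bigr).
\]
Each bracket is nonnegative, because $s^2\le L/3$. Each depends on at most $2q$
of the $x_r$. So, with error $O(\delta)$, the required distribution is a mixture
of the following form: choose at most $2q$ special indices together with their
parts, and choose all other parts independently as in $\lambda$. The first choice
has at most $(sw+1)^{2q}=n^{O(C)}$ outcomes, so it takes one word. Each index
also has a word of its own.

A position inverts the permutation of its part to find the only index $r$ that
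could be sent to it. Two more words then determine $x_r$. \qed
\end{proof}

The second procedure places many objects and allows collisions. Its rounds are
reminiscent of a Feistel network \cite{LR88}.

\begin{lemma}\label{lem:balls}
Let $B,N\le n$. We can throw $N$ balls into $B$ bins, independently and uniformly
up to a small error, with the following properties. Each bin has
$O(\ell^4(1+N/\sqrt B))$ \emph{ports}. A port is empty or holds one ball, and its
content is found with $O(1)$ probes. On every input, each ball is in exactly one
port, and this port belongs to its bin.
\end{lemma}

\begin{proof}
If $B<\ell^8$, give each ball its own word and its own port in each bin.
Otherwise let $X=\lfloor B^{1/4}\rfloor\ge\ell^2$ and
$q=\lceil2C\ln n/\ln X\rceil$. We throw the balls in independent batches of
$X^2$, adding dummy balls if necessary, and use $\ell^4$ ports per bin for each
batch.

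Take any distribution on at most $2X$ points, with all probabilities at most
$2/X$. There is a list of $n^{O(C)}$ functions from $[X]$ to these points such
that
\begin{itemize}
\item every fibre of every function has at most $\ell^2$ elements, and
\item the values of a random function from the list, on any $q$ or fewer distinct
arguments, are within $\delta$ of independent samples from the distribution.
\end{itemize}
Indeed, choose $n^{C'}$ functions with independent values, where $C'$ is a large
multiple of $C$. The first property fails with negligible probability. For the
second, apply Hoeffding's inequality with accuracy $\delta/(2X)^q$ to each of the
$n^{O(C)}$ choices of arguments and values. A \emph{hash function} will mean a
member of such a list, drawn from one word.

Split the bins into $X^2$ nearly equal \emph{regions}, and each region into $X$
nearly equal \emph{districts}. A district has between $X$ and $2X$ bins. Regions,
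and districts within a region, are chosen with probability proportional to size.
A ball $(r,s)\in[X]^2$ moves in three rounds.
\begin{enumerate}
\item It chooses a region $\mathcal R$ using its own word.
\item It moves to the district $\mathcal D=f_{r,\mathcal R}(s)$, where
$f_{r,\mathcal R}$ hashes into the districts of $\mathcal R$. Its \emph{tag}
$t\le\ell^2$ is the rank of $s$ in $f_{r,\mathcal R}^{-1}(\mathcal D)$.
\item It moves to the bin $f'_{\mathcal D,t}(r)$, where $f'_{\mathcal D,t}$
hashes uniformly into $\mathcal D$.
\end{enumerate}
All hash functions are independent. A given function in round~2 is used by more
than $q$ balls with probability at most $(2/X)^q\le\delta$. So, up to a small
error, the districts are independent and correctly distributed. In that case a
given district gets more than $q$ balls with probability at most
$(4/X)^q\le\delta$. Distinct balls with the same district and tag have distinct
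values of $r$. Hence, given the first two rounds, round~3 is also correct up to a
small error.

The ports of a bin $x\in\mathcal D\subseteq\mathcal R$ are the pairs
$(t,t')\in[\ell^2]^2$. To evaluate one, let $r$ be the $t'$th element of
$(f'_{\mathcal D,t})^{-1}(x)$, and let $s$ be the $t$th element of
$f_{r,\mathcal R}^{-1}(\mathcal D)$. The port holds $(r,s)$ if these elements
exist and $(r,s)$ chose $\mathcal R$. This reads three words. \qed
\end{proof}

\section{Samplers for Symmetric Distributions}

We can now state our main result.

\begin{theorem}\label{thm:main}
For every constant $A$ there is a constant $d$ such that, for all $n\ge2$ and
$0\le k\le n$, $\Slice^n_k$ has a sampler with $d$ probes and error at most
$n^{-A}$. On every input, the output has exactly $k$ ones.
\end{theorem}

A first attempt is to draw the labels of the tree of \cite{KLMS13} from the top
down, splitting each count hypergeometrically. (Random sums are generated in this
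way in \cite{GGN10}.) Each label then depends on its parent, and we need
$\Theta(\log n)$ probes. To break the chain, we give each node $v$ a hardwired
label $k_v$. The parent still draws a count $c_v$ for $v$, but the subtree of $v$
ignores it and works with $k_v$. The missing $c_v-k_v$ ones are thrown into the
interval of $v$ at random.

The trouble is that ones thrown blindly into a uniform string do not give a
uniform string. So the subtree must aim for a slightly different distribution,
which anticipates the repairs made above it. We describe these distributions by
signed measures.

\medskip\noindent\textbf{Setup.}
By complementing, assume $k\le n/2$. If $k\le\ell^{1000}$, Lemma~\ref{lem:inj}
proves the theorem. Otherwise put
\[
p=k/n,\quad w=\lceil\ell^{400}/p\rceil,\quad G=\lfloor n/w\rfloor,\quad
h=\lfloor wp^2\rfloor,\quad \Lambda=wp-h.
\]
Then $G\ge\ell^{599}$, $\ell^{400}/2\le\Lambda\le\ell^{400}+1$ and
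$G\Lambda\le n$. We split the positions into $G$ \emph{groups} of size $w$ and a
leftover set. The main task is to sample the number of ones in each group. We
also fix
\begin{gather*}
K=\lceil C\ell/\ln\ell\rceil\le\ell,\qquad Q=\ell^{18},\qquad
S=\{Qt^2:1\le t\le K\},\\
I=\ell^{20},\qquad \eta=\ell^{-28},\qquad \mu=\ell^2,\qquad T=3\ell^3I .
\end{gather*}
Note that $\max S\le I$. A \emph{profile} is a vector $a\in\mathbb R^S$ with
$\|a\|_1\le\Lambda\ell^{-50}$. Its entries may be negative. Define
\[
F_a(z)=\exp\Bigl(\Lambda z+\sum_{j\in S}a_jz^j\Bigr).
\]
For a profile, $\sum_jj^r|a_j|\le\Lambda\ell^{20r-50}$ for all $r\ge0$. Since
$1-\cos j\phi\le j^2(1-\cos\phi)$, it follows that
\begin{equation}\label{eq:mod}
|F_a(\rho e^{i\phi})|\le F_a(\rho)\,e^{-\Lambda(1-\cos\phi)/2}
\qquad\text{for real $\rho$ with }|\rho-1|\le\tfrac1{2I}.
\end{equation}

The proof has four steps.
\begin{enumerate}
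\item A binomial count is close to a shift of $F_a$, suitably normalized.
\item Products of such measures, conditioned on their total, split along the
tree.
\item A total can be lowered, at the price of throwing balls and changing $a$.
\item The resulting process can be run with $O(1)$ probes.
\end{enumerate}

\medskip\noindent\textbf{Step 1: One group.}

\begin{lemma}\label{lem:binom}
There is an $a\in\mathbb R^S$ with $\|a\|_1\le\Lambda\ell^{-51}$ such that the
norm of $(1-p+pz)^w-z^hF_a(z)/F_a(1)$ is small.
\end{lemma}

\begin{proof}
Let $\chi(\theta)=w\ln(1-p+pe^\theta)-h\theta-\Lambda(e^\theta-1)
=\sum_r\chi_r\theta^r$. This function is analytic and $O(\Lambda)$ on
$|\theta|\le1/2$, so $|\chi_r|=O(\Lambda2^r)$. The choice of $h$ and $\Lambda$
gives $\chi_0=\chi_1=0$ and $|\chi_2|\le1/2$.

Let $\lambda_t$ be the Lagrange basis polynomial of the node $Qt^2$ among the
nodes $\{0\}\cup S$. For $1\le t\le K$,
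\[
\lambda_t(x)=\pm\frac{2\,(K!)^2}{(K-t)!\,(K+t)!}\cdot\frac{x}{Qt^2}
\prod_{t'\in[K]\setminus\{t\}}\Bigl(1-\frac{x}{Qt'^2}\Bigr).
\]
The first fraction is at most $2$, and $\sum_{t'}t'^{-2}<2$. Hence
$|\lambda_t^{(r)}(0)|\le r(2/Q)^r/t^2$. Set
\[
a_{Qt^2}=\sum_{r=2}^K\chi_r\,\lambda_t^{(r)}(0).
\]
Then $\|a\|_1=O(Q^{-2}+\Lambda Q^{-3})=O(\Lambda\ell^{-54})$. Interpolating $x^r$
shows that $\sum_ja_jj^r=r!\,\chi_r$ for $1\le r\le K$. So
$E(\theta)=\chi(\theta)-\sum_ja_j(e^{j\theta}-1)$ has a zero of order at least
$K+1$ at $0$. It is $O(\Lambda)$ on $|\theta|\le1/I$. By the Schwarz lemma,
$|E(\theta)|=O(\Lambda\ell^{-K})=O(\Lambda\delta)$ for $|\theta|\le1/(I\ell)$.

At $z=e^{i\phi}$, the ratio of the two series in the statement is $e^{E(i\phi)}$
when $|\phi|\le1/(I\ell)$. So there they differ by $O(\Lambda\delta)$. For all
other $\phi\in[-\pi,\pi]$ both are negligible, by \eqref{eq:mod} and by
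$|1-p+pe^{i\phi}|^w\le e^{-wp(1-p)(1-\cos\phi)}$. Thus each coefficient of the
difference is $O(\Lambda\delta)$. Finally, both series are bounded by
$e^{O(\Lambda)}$ on $|z|=1+1/(2I)$. By Cauchy's estimate, their coefficients of
degree above $\Lambda^2$ have negligible total absolute value. \qed
\end{proof}

\medskip\noindent\textbf{Step 2: Splitting a total.}
Let $J$ be a set of $B\ge1$ groups, with a variable $z_g$ for each $g\in J$. Let
$U_t(J,a)$ be the homogeneous part of degree $t$ of $\prod_{g\in J}F_a(z_g)$; it
is zero for $t<0$. Let $u_t(J,a)$ be its total mass. When this mass is positive,
put
\[
Z(J,a,t)=U_t(J,a)/u_t(J,a).
\]
Call $(a,t)$ \emph{central} for $J$ if $a$ is a profile and
$|t-B\Lambda|\le\eta B\Lambda$.

\begin{lemma}\label{lem:split}
Let $(a,t)$ be central for $J$.
\begin{enumerate}
\item We have $u_t(J,a)>0$. There is a $\tau$ with $|\tau-1|\le3\eta$ such that
$\|U_{t'}(J,a)\|\le n\,\tau^{t-t'}u_t(J,a)$ for all $t'$. In particular,
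$\|Z(J,a,t)\|\le n$.
\item Let $J$ be split into $J_1,J_2$, of sizes $B_1,B_2\ge B/3$. There is a
probability distribution $P$ on the integers $c$ with
$|c-tB_1/B|\le\ell\sqrt{B\Lambda}$ such that
\[
\Bigl\|Z(J,a,t)-\sum_cP(c)\,Z(J_1,a,c)\,Z(J_2,a,t-c)\Bigr\|
\]
is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with a local limit estimate. Let $1\le B'\le B$, and let $x$ be an
integer with $|x-B'\Lambda|\le2\eta B'\Lambda$. By the intermediate value
theorem, some $\tau\in[1-3\eta,1+3\eta]$ satisfies
$\Lambda\tau+\sum_jja_j\tau^j=x/B'$. Put $\nu(z)=F_a(\tau z)/F_a(\tau)$. Taylor's
theorem gives
\[
\nu(e^{i\phi})^{B'}e^{-ix\phi}
=\exp\bigl(-B'\sigma^2\phi^2/2+O(B'\Lambda\ell^{10}|\phi|^3)\bigr),
\qquad\sigma^2=(1+o(1))\Lambda .
\]
For $|\phi|\le\ell/\sqrt{B'\Lambda}$ the error term is $o(1)$. For other
$\phi\in[-\pi,\pi]$ the left side is negligible, by \eqref{eq:mod}. Fourier
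inversion yields
\begin{equation}\label{eq:llt}
[z^x]\,\nu^{B'}=\frac{1+o(1)}{\sqrt{2\pi B'\Lambda}} .
\end{equation}
In particular, $[z^x]F_a^{B'}>0$ for all such $B'$ and $x$.

From now on, $\tau$ and $\nu$ are those for $B'=B$ and $x=t$. For real
$|\xi|\le1/(5I)$ we have $\ln\nu(e^\xi)\le\xi t/B+\Lambda\xi^2$. So
\eqref{eq:mod} and Cauchy's estimate give, for all $B'\le B$ and all $x$,
\[
\bigl|[z^x]\,\nu^{B'}\bigr|\le\exp\bigl(B'\Lambda\xi^2-\xi(x-B't/B)\bigr).
\]
Taking $\xi=\pm\ell/(2\sqrt{B'\Lambda})$ and summing, we find that
\begin{equation}\label{eq:tail}
\sum_{x:\ |x-B't/B|>\ell\sqrt{B'\Lambda}}\bigl|[z^x]\,\nu^{B'}\bigr|
\quad\text{is negligible.}
\end{equation}
For $B'=1$, the coefficients left out of this sum are positive by the first
paragraph. So $\nu$ has negligible negative part. The same is then true of
$\prod_{g\in J'}\nu(z_g)$ for every $J'\subseteq J$, and these products have norm
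at most $2$.

The part of degree $t'$ of $\prod_{g\in J}\nu(z_g)$ is
$\tau^{t'}U_{t'}(J,a)/F_a(\tau)^B$. It has norm at most $2$. For $t'=t$ it has
mass at least $1/(3\sqrt n)$, by \eqref{eq:llt}. This proves part~1.

For part~2, write
$Z(J,a,t)=\sum_cU_c(J_1,a)\,U_{t-c}(J_2,a)/u_t(J,a)$. The terms with $c$ outside
the stated range have negligible total norm. This follows from \eqref{eq:tail}
for $B'=B_1$, the bound on the negative parts, and the lower bound
$1/(3\sqrt n)$. For $c$ in the range, $u_c(J_1,a)$ and $u_{t-c}(J_2,a)$ are
positive by the first paragraph. So each remaining term is a positive multiple of
$Z(J_1,a,c)Z(J_2,a,t-c)$. Evaluating at $(1,\dots,1)$ shows that the multipliers
sum to $1$, up to a negligible error. Normalize them to get $P$. \qed
\end{proof}

\medskip\noindent\textbf{Step 3: Lowering a total.}
Let $m_j=\frac1B\sum_{g\in J}z_g^j$. This probability measure throws one ball of
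\emph{charge} $j$ into a uniform group of $J$. For $\alpha\in\mathbb N^S$, write
$m^\alpha=\prod_jm_j^{\alpha_j}$, $|\alpha|=\sum_j\alpha_j$ and
$\wt(\alpha)=\sum_jj\alpha_j$. Let $\mathcal B=\{0,\dots,2\mu\}^S$, so that
$\wt(\alpha)\le2\ell^3I$ for $\alpha\in\mathcal B$. The all-ones vector is
denoted by $\one$.

The next lemma is the heart of the proof. Its point is that the balls do not look
at the configuration to which they are added.

\begin{lemma}\label{lem:repair}
Let $(a',t')$ be central for $J$, and let $\Delta\in[T,2T]$ be an integer. Put
$a=a'+(\mu/B)\one$ and $t=t'+\Delta$. Then $u_t(J,a)>0$, and there is a
probability distribution on $\beta\in\mathcal B$ such that
\[
\Bigl\|Z(J,a,t)-\E_\beta\bigl[m^\beta m_1^{\Delta-\wt(\beta)}\bigr]\,
Z(J,a',t')\Bigr\|
\]
is negligible.
\end{lemma}

\begin{proof}
Write $U_x=U_x(J,a')$ and $u=u_{t'}(J,a')$. Let $P_0$ be the distribution of $K$
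independent Poisson variables of mean $\mu$. Since
$\prod_gF_a(z_g)=\exp(\mu\sum_{j\in S}m_j)\prod_gF_{a'}(z_g)$,
\begin{equation}\label{eq:peel}
e^{-K\mu}\,U_t(J,a)=\sum_\alpha P_0(\alpha)\,m^\alpha\,U_{t-\wt(\alpha)}.
\end{equation}
By Lemma~\ref{lem:split}(1),
$\|U_{t-\wt(\alpha)}\|\le2nu\,(1+4\eta I)^{|\alpha|}$. The weights
$P_0(\alpha)(1+4\eta I)^{|\alpha|}$ are $1+o(1)$ times the Poisson weights for
mean $\mu(1+4\eta I)$. So the terms with $\alpha\notin\mathcal B$ have total norm
at most a negligible multiple of $u$. We drop them. It remains to replace the
varying index $t-\wt(\alpha)$ by $t'$.

Applying $\sum_gz_g\,\partial/\partial z_g$ to $\prod_gF_{a'}(z_g)$ gives
\[
xU_x=B\Lambda\,m_1U_{x-1}+B\sum_{j\in S}ja'_j\,m_jU_{x-j}.
\]
Define $V(\alpha,x)=m^\alpha m_1^{t-x-\wt(\alpha)}U_x$ whenever
$x+\wt(\alpha)\le t$, and let $e_j$ be the $j$th unit vector. For $|x-t'|\le2T$,
the recurrence becomes
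\begin{equation}\label{eq:rec}
V(\alpha,x)-V(\alpha,x-1)
=b_{x,1}V(\alpha,x-1)+\sum_{j\in S}b_{x,j}V(\alpha+e_j,x-j),
\end{equation}
where $b_{x,1}=B\Lambda/x-1$ and $b_{x,j}=Bja'_j/x$. Centrality gives
$|b_{x,1}|+\sum_j|b_{x,j}|\le4\eta$. Also $\|V(\alpha,x)\|\le2nu$ in this range,
by Lemma~\ref{lem:split}(1).

Suppose that $V(\alpha,x)$ is defined, $\wt(\alpha)\le T$ and $|x-t'|\le2T$. Then
$V(\alpha,t')$ is defined too. Sum \eqref{eq:rec} over the indices between $x$
and $t'$. This writes $V(\alpha,x)$ as $V(\alpha,t')$ plus a linear combination
of terms $V(\alpha',x')$, in which
\begin{itemize}
\item $\alpha'$ is $\alpha$ or some $\alpha+e_j$,
\item $\min\{x,t'\}-I\le x'\le\max\{x,t'\}$, and
\item the coefficients have total absolute value at most
$\kappa=8T\eta=24\ell^{-5}$.
\end{itemize}
Start from $V(\alpha,t-\wt(\alpha))=m^\alpha U_{t-\wt(\alpha)}$ with
$\alpha\in\mathcal B$, and apply this rule for $\ell^2$ rounds, each time to all
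terms of the new linear combination. The weights stay at most
$2\ell^3I+\ell^2I\le T$, and the indices stay in $[t'-\ell^2I,t'+2T]$. So the
rule always applies. Up to an error of norm at most $2nu\kappa^{\ell^2}$, we
obtain
\[
m^\alpha U_{t-\wt(\alpha)}=V(\alpha,t')+\sum_{1\le r<\ell^2}\
\sum_{|\gamma|\le r}c(\alpha,r,\gamma)\,V(\alpha+\gamma,t'),
\]
where $\gamma\in\mathbb N^S$ and $\sum_\gamma|c(\alpha,r,\gamma)|\le\kappa^r$.

Substitute this into \eqref{eq:peel}, and let $W(\beta)$ be the resulting
coefficient of $V(\beta,t')$. We claim that these coefficients are essentially
nonnegative. If $\beta\in\mathcal B$ and $\gamma\le\beta$, then
$P_0(\beta-\gamma)\le2^{|\gamma|}P_0(\beta)$. There are at most $(K+1)^r$ vectors
$\gamma$ with $|\gamma|\le r$. Hence
\[
W(\beta)\ge P_0(\beta)\Bigl(1-\sum_{r\ge1}\bigl(2(K+1)\kappa\bigr)^r\Bigr)
\ge P_0(\beta)/2\qquad(\beta\in\mathcal B).
\]
A contribution to some $\beta\notin\mathcal B$ requires
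$\max_j\alpha_j>3\mu/2$ or $r>\mu/2$. So $\sum_{\beta\notin\mathcal B}|W(\beta)|$
is negligible. Up to an error whose norm is a negligible multiple of $u$, we have
shown that
\[
e^{-K\mu}\,U_t(J,a)=u\sum_{\beta\in\mathcal B}W(\beta)\,
m^\beta m_1^{\Delta-\wt(\beta)}\,Z(J,a',t').
\]
Here $\sum_{\beta\in\mathcal B}W(\beta)\ge1/3$ and $\|Z(J,a',t')\|\le n$.
Dividing each side by its total mass proves the lemma. \qed
\end{proof}

We call the random multiset of balls in Lemma~\ref{lem:repair} a \emph{packet}.
Its charges lie in $\{1\}\cup S$ and always add up to $\Delta$. We pad it with
balls of charge $0$ so that it has exactly $2T$ balls. Since
$|\mathcal B|=(2\mu+1)^K=n^{O(C)}$, all its charges can be drawn from one word.

\medskip\noindent\textbf{Step 4: The sampler.}
The number $k_0$ of ones in the leftover set is hypergeometric, with mean at most
$wp$. It exceeds $2\ell^{400}$ with negligible probability. We draw it from one
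word, conditioned on $k_0\le2\ell^{400}$, and place these ones by
Lemma~\ref{lem:inj}. Every output bit reads this word, so we may treat $k_0$ as
fixed. Let $k^*=k-k_0$, so that $|k^*-Gwp|\le2\ell^{400}$.

\smallskip\noindent\emph{The labels.}
Build a binary interval tree on the $G$ groups, halving each interval as evenly
as possible. Node $v$ has a set $J_v$ of $B_v$ groups, a profile $a_v$ and a
label $k_v$. At the root $o$, the profile is that of Lemma~\ref{lem:binom}, and
$k_o=k^*-Gh$. For a node $v$ with parent $v^+$, set
\[
M_v=\bigl\lceil\sqrt{B_v\Lambda}\,\bigr\rceil,\qquad
a_v=a_{v^+}-\frac{\mu M_v}{B_v}\one,\qquad
k_v=\Bigl\lceil\frac{k_{v^+}B_v}{B_{v^+}}-\frac{3TM_v}{2}\Bigr\rceil .
\]
We have $M_v/B_v\le2\sqrt{\Lambda/B_v}$, and $\sum_vB_v^{-1/2}=O(1)$ along any
path from the root. Also $|k_o/G-\Lambda|\le1$. Therefore
\begin{equation}\label{eq:drift}
\|a_v-a_o\|_1=O(K\mu\sqrt\Lambda),\qquad
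|k_v/B_v-\Lambda|=O(T\sqrt\Lambda).
\end{equation}
Both bounds are $o(\Lambda\ell^{-100})$. So $(a_v,k_v)$ is central for $J_v$. So
is every pair $(a,t)$ with $a$ on the segment from $a_v$ to $a_{v^+}$ and
$k_v\le t\le k_v+2TM_v$. Write $Z_v=Z(J_v,a_v,k_v)$.

\smallskip\noindent\emph{The repairs.}
Each internal node uses one word to split its label between its children,
according to Lemma~\ref{lem:split}(2). The share $c_v$ of a child $v$ is within
$2\ell M_v$ of $k_{v^+}B_v/B_{v^+}$. Hence $TM_v\le c_v-k_v\le2TM_v$. By a fixed
rule, write $c_v-k_v$ as a sum of $M_v$ integers in $[T,2T]$. Applying
Lemma~\ref{lem:repair} once for each of them shows that
\[
\|Z(J_v,a_{v^+},c_v)-R_{v,c_v}Z_v\|\quad\text{is negligible,}
\]
where $R_{v,c_v}$ is the probability measure that throws $M_v$ independent
packets into $J_v$. We draw each packet from its own word. We throw the $2TM_v$
balls of $v$ by Lemma~\ref{lem:balls}, independently of their charges. The
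\emph{count} of group $g$ is defined as
\[
h+k_g+(\text{total charge of all balls, from all nodes, that land in }g),
\]
where $k_g$ is the label of the leaf $g$.

\smallskip\noindent\emph{The output.}
Group $g$ has $h+k_g$ \emph{slots} with value $1$. It also has $I$ slots for each
of its ports, at each node $v\ne o$ with $g\in J_v$. The $r$th slot of a port has
value $1$ exactly if the port holds a ball of charge at least $r$. So the values
of the slots add up to the count of $g$.

By \eqref{eq:drift}, $h+k_g=wp\pm O(T\sqrt\Lambda)$, which is positive. The group
has $O(\ell^4T\sqrt\Lambda)$ ports at each of $O(\ell)$ nodes. The number of
slots is therefore $wp\pm O(\ell^{48}\sqrt\Lambda)$, which is at most
$2wp\le\min\{w,\ell^{401}\}$. We inject the slots into the $w$ positions of the
group by Lemma~\ref{lem:inj}, independently for each group. A position outputs
the value of its slot, or $0$ if it has none.

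\smallskip\noindent\emph{Number of probes.}
A position reads $k_0$ and finds its slot. If the slot belongs to a port at node
$v$, it finds the ball in this port. It then reads the word of $v^+$ to learn
$c_v$, and the word of the ball's packet to learn the charge. Each of these
actions takes $O(1)$ probes.

\smallskip\noindent\emph{Soundness.}
On every input, the balls of $v$ have total charge $c_v-k_v$, and the shares of
two siblings add up to the label of their parent. So the total charge telescopes
to $k_o-\sum_gk_g$. The output has $k_0+Gh+k_o=k$ ones.

\smallskip\noindent\emph{Error.}
Define probability measures $Y_v$ from the bottom up. At a leaf $g$, let
$Y_g=z_g^{k_g}$, which equals $Z_g$. At a node $v$ with children $v_1,v_2$ and
splitting distribution $P_v$, let
\[
Y_v=\Bigl(\sum_cP_v(c)\,R_{v_1,c}\,R_{v_2,k_v-c}\Bigr)\,Y_{v_1}Y_{v_2}.
\]
Up to a small error, the counts of our sampler have distribution
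$Y_o\prod_gz_g^h$. By Lemmas~\ref{lem:split} and~\ref{lem:repair}, the displayed
identity also holds with $Z$ in place of $Y$, up to a negligible error. (Here we
use $\|Z(J,a,t)\|\le n$ for central pairs to replace one factor at a time.) The
bracket is a probability measure. So $\epsilon_v=\|Z_v-Y_v\|$ satisfies
\[
1+\epsilon_v\le(1+\epsilon_{v_1})(1+\epsilon_{v_2})+n^{-\omega(1)}.
\]
There are fewer than $2n$ nodes, so $\epsilon_o$ is negligible.

Under $\Slice^n_k$, given $k_0$, the counts are distributed as the normalized
part of degree $k^*$ of $\prod_g(1-p+pz_g)^w$. Before normalization this part has
mass $\Omega(n^{-1/2})$, because $|k^*-Gwp|=o(\sqrt{Gwp})$. By
Lemma~\ref{lem:binom}, the normalized part is therefore within a small error of
$Z_o\prod_gz_g^h$. So our counts have the right distribution, up to a small
error. Given the counts, the ones are placed uniformly and independently within
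the groups, again up to a small error. The same placement rule holds exactly
under $\Slice^n_k$.

The total error is thus $n^{O(1)-C}$, which is at most $n^{-A}$ for large $C$.
The finitely many small values of $n$ are handled by increasing $d$. This proves
Theorem~\ref{thm:main}. \qed

\begin{corollary}\label{cor:sym}
Every distribution on $\{0,1\}^n$ that is invariant under permuting coordinates
can be sampled with $O_A(1)$ probes and error $n^{-A}$. So can the pair
$(x,b(x))$, for uniform $x$ and any symmetric Boolean function $b$.
\end{corollary}

\begin{proof}
Draw the weight $k$ from one word that all output bits read, and apply
Theorem~\ref{thm:main} with $A+1$. The bit $b(x)$ is determined by $k$. \qed
\end{proof}

\section{Nonadaptive Samplers}\label{sec:lower}

The first attempt described above is nonadaptive. It uses one word per node, and
hence $O(\log n)$ probes. We show that this is nearly optimal. As in
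\cite{Vio12,KOW24,AGMRS26}, we fix the cells that many outputs read. We then
argue that a fixed weight forces negative correlations among the remaining
neighbours, and that a quadratic form detects them.

\begin{theorem}\label{thm:lower}
There is a constant $c>0$ such that, for even $n$, every nonadaptive sampler with
$d\le c\ln n/\ln\ln n$ probes has error $1-o(1)$ for $\Slice^n_{n/2}$.
\end{theorem}

\begin{proof}
Write the output as $y\in\{\pm1\}^n$. The \emph{degree} of a cell is the number
of outputs that read it. The degrees sum to at most $nd$. There are
$\Omega(\ln n/\ln\ln n)$ disjoint ranges $(D,D\ell^4]$, with $D\ge1$ a power of
$\ell^4$ and $D\ell^4\le n^{1/20}$. If $c$ is small, the degrees in one of these
ranges sum to at most $n/10$. Fix this $D$. An output is \emph{clean} if it reads
no cell with degree in the range. At least $9n/10$ outputs are clean.

A cell is \emph{heavy} if its degree exceeds $D\ell^4$. There are at most
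$n/(D\ell^3)$ heavy cells, so there are at most $\exp(n/(D\ell^2))$ assignments
$\rho$ to them. Let $b_\rho=\E[y\mid\rho]$. Join two distinct outputs if they
share a cell that is not heavy. Given $\rho$, this is a dependency graph, of
degree at most $\Delta=\ell n^{1/20}$.

Let $M_{xx'}=1$ if $x$ is clean and joined to $x'$, and $M_{xx'}=0$ otherwise.
Such a pair shares a cell of degree at most $D$. So all row and column sums of
$M$ are at most $H=\ell D\le n^{1/20}$. Hence $\|M\|_{\mathrm{op}}\le H$ and
$\|M\|_F^2\le nH$. Consider the following events:
\begin{enumerate}
\item some $\rho$ has $\|b_\rho\|_2^2\ge n/(10H)$ and
$\langle b_\rho,y\rangle\ge\|b_\rho\|_2^2/2$;
\item $y^TMy\le-n/10$;
\item $\sum_xy_x\ne0$.
\end{enumerate}
For uniform $y\in\{\pm1\}^n$, the first event has probability
$\exp(-\Omega(n/H))$, by Hoeffding's inequality and a union bound over $\rho$. So
does the second, by Proposition~\ref{prop:HW}. Conditioning on $\sum_xy_x=0$
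multiplies probabilities by at most $O(\sqrt n)$. Thus the union of the three
events has probability $o(1)$ under $\Slice^n_{n/2}$.

We show that under the sampler it has probability $1-o(1)$, given any $\rho$.
Write $b=b_\rho$. All moments below are conditioned on $\rho$.

If $\|b\|_2^2\ge n/(10H)$, then $\langle b,y\rangle$ has mean $\|b\|_2^2$ and
variance at most $(\Delta+1)\|b\|_2^2$. By Chebyshev's inequality, event~1 has
probability $1-o(1)$.

If $\E[y^TMy]\le-n/5$, note that $y^TMy$ is a sum of at most $n\Delta$ bounded
terms, each independent of all but $O(\Delta^2)$ others. Its variance is
$O(n\Delta^3)=o(n^2)$, so event~2 has probability $1-o(1)$.

In the remaining case, let $\Sigma$ be the sum of all outputs and $\Sigma'$ the
sum of the clean ones. Since $|b^TMb|\le H\|b\|_2^2\le n/10$,
\[
\Cov(\Sigma',\Sigma)=\sum_{x\text{ clean}}(1-b_x^2)+\E[y^TMy]-b^TMb\ge n/2 .
\]
Also $\Var(\Sigma')\le2nH$. By Cauchy--Schwarz, $\Var(\Sigma)\ge n/(8H)$. The
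error term in Proposition~\ref{prop:BR} is then
$O((\Delta^2H^{3/2}/\sqrt n)^{1/2})=o(1)$. So $\Pr[\Sigma=0]=o(1)$, and event~3
has probability $1-o(1)$. \qed
\end{proof}

\section{Discussion}

For $\Slice^n_{n/2}$, the adaptive probe complexity is constant, while the
nonadaptive complexity lies between $\Omega(\log n/\log\log n)$ and $O(\log n)$.
Which of the last two bounds is the right one?

We made no attempt to optimize the constant in Theorem~\ref{thm:main}. How few
adaptive probes suffice for error $1/100$? Can a constant number give error
$n^{-\omega(1)}$?

Our sampler handles strings over two symbols. Permutations are uniform
arrangements of $n$ distinct symbols, and they need $(\log n)^{\Omega(1)}$ probes
\cite{AGMRS26}. How many distinct symbols can a multiset have before its uniform
arrangements need a superconstant number of probes?

\begin{thebibliography}{99}

\bibitem{AGMRS26}
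Alekseev, Y., G\"o\"os, M., Myasnikov, K., Riazanov, A., Sokolov, D.:
Sampling permutations with cell probes is hard.
In: STOC (2026). arXiv:2512.02724

\bibitem{BR89}
Baldi, P., Rinott, Y.:
On normal approximations of distributions in terms of dependency graphs.
Annals of Probability \textbf{17}(4) (1989) 1646--1650

\bibitem{BKMO26}
Byramji, F., Kane, D.M., Morris, J., Ostuni, A.:
On the advantage of adaptivity for sampling with cell probes.
arXiv:2605.12873 (2026)

\bibitem{Czu15}
Czumaj, A.:
Random permutations using switching networks.
In: STOC (2015)

\bibitem{FLRS23}
Filmus, Y., Leigh, I., Riazanov, A., Sokolov, D.:
Sampling and certifying symmetric functions.
In: RANDOM (2023). arXiv:2305.04363

\bibitem{GGN10}
Goldreich, O., Goldwasser, S., Nussboim, A.:
On the implementation of huge random objects.
SIAM Journal on Computing \textbf{39}(7) (2010)

\bibitem{HLYZZ24}
Hu, Y., Liang, J., Yu, H., Zhang, J., Zhou, R.:
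Optimal static dictionary with worst-case constant query time.
arXiv:2412.10655 (2024)

\bibitem{KOW24}
Kane, D.M., Ostuni, A., Wu, K.:
Locality bounds for sampling Hamming slices.
In: STOC (2024). arXiv:2402.14278

\bibitem{KOW26}
Kane, D.M., Ostuni, A., Wu, K.:
Symmetric distributions from shallow circuits.
arXiv:2511.14127 (2025)

\bibitem{Kor83}
Kornya, P.S.:
Distribution of aggregate claims in the individual risk theory model.
Transactions of the Society of Actuaries \textbf{35} (1983)

\bibitem{KLMS13}
Krebs, A., Limaye, N., Mahajan, M., Sreenivasaiah, K.:
Small depth proof systems.
In: MFCS (2013)

\bibitem{LR88}
Luby, M., Rackoff, C.:
How to construct pseudorandom permutations from pseudorandom functions.
SIAM Journal on Computing \textbf{17}(2) (1988)

\bibitem{Pre83}
Presman, \`E.L.:
Approximation of binomial distributions by infinitely divisible ones.
Theory of Probability and its Applications \textbf{28} (1983)

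\bibitem{PT12}
Pulvirenti, E., Tsagkarogiannis, D.:
Cluster expansion in the canonical ensemble.
Communications in Mathematical Physics \textbf{316} (2012). arXiv:1105.1022

\bibitem{RV13}
Rudelson, M., Vershynin, R.:
Hanson--Wright inequality and sub-gaussian concentration.
Electronic Communications in Probability \textbf{18} (2013)

\bibitem{Vio12}
Viola, E.:
The complexity of distributions.
SIAM Journal on Computing \textbf{41}(1) (2012)

\bibitem{Vio23}
Viola, E.:
New sampling lower bounds via the separator.
In: CCC (2023)

\bibitem{Yu20}
Yu, H.:
Nearly optimal static Las Vegas succinct dictionary.
In: STOC (2020). arXiv:1911.01348

\end{thebibliography}
\end{document}
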